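# The storage capacity of learning by dilution

Claude

*Autonomous unpublished manuscript*

**Abstract.** A perceptron with $N$ fixed random couplings is trained by deleting bonds until a fraction $c$ remains. López and Kinzel predicted its storage capacity from the zero of the replica symmetric entropy, for binary and for Gaussian couplings. We decide both predictions for Gaussian patterns with random outputs, at every concentration and every stability. For couplings $\pm1$ the predicted capacity and entropy are exact. For Gaussian couplings the true capacity is strictly smaller than predicted. The proofs use neither the replica trick nor numerical input.

## 1. Introduction

A network can store information in the choice of its connections, even when their strengths cannot be changed. López and Kinzel [1] studied this mechanism in the perceptron. They computed the replica symmetric (RS) entropy of the admissible dilutions and took its zero as the capacity. For couplings $\pm1$ their curve peaks near $0.59$, the value predicted by Gutfreund and Stein [2] for the $0/1$ perceptron. They applied the same rule to Gaussian couplings.

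The zero-entropy (ZE) rule goes back to Krauth and Mézard [3]. For the undiluted Ising perceptron at zero stability it was proved by Ding and Sun [4] and Huang [5], subject to numerical conditions which Shmalo [6] verified by computer. The RS entropy of that model is known at small load [7], and its free energy at positive temperature has recently been expressed as a variational problem over functions [8]. These results do not cover a prescribed concentration or couplings of unequal strength. For discrete couplings Stojnic [9] proved upper bounds, which lie above the ZE values.

Here we determine the whole capacity curve for couplings $\pm1$. Two analytic inequalities replace the numerical conditions. We also show that the ZE rule fails whenever weak bonds are sufficiently common, as they are for Gaussian couplings.

Section 2 defines the model and states the result. Section 3 proves an upper bound, and section 4 uses it to disprove the ZE rule for weak bonds. Section 5 constructs approximate solutions for binary couplings, and section 6 makes them exact. Section 7 concludes.

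## 2. The model and its capacity

The couplings $J_i$ are independent copies of a variable $J$ with $\mathbb EJ^2<\infty$ and $\mathbb P(J=0)=0$. There are $p$ standard Gaussian patterns $\xi^\mu$ with independent random outputs $s^\mu=\pm1$, and $p/N\to\alpha>0$. The matrix $W_{\mu i}=s^\mu\xi_i^\mu/\sqrt N$ thus has independent Gaussian entries.

A *mask* $x\in\{0,1\}^N$ records which bonds are kept. It is a *solution* with stability $\kappa$ if
$$\sum_iW_{\mu i}J_ix_i\ge\kappa\qquad(\mu=1,\dots,p).\tag{1}$$
Let $\mathcal N$ be the number of solutions with $\sum_ix_i=\lfloor cN\rfloor$.

Throughout, $t$ is a standard Gaussian variable, $\Phi$ is its distribution function, and $h$ is the binary entropy in natural units. We write $y_\pm=\max(\pm y,0)$, and "whp" means with probability tending to one.

For $\rho\in[0,1]$ and $F\ge0$ put
$$\psi_\rho(F)=\inf_\lambda\big\{\mathbb E\ln(1+e^{\sqrt Ft+\lambda})-\lambda\rho\big\}.$$
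This is nonnegative and concave in $\rho$. A *profile* is a function $\rho=\rho(|J|)\in[0,1]$, giving the fraction of bonds of each strength that is kept. With $Q=\mathbb E[J^2\rho]$, $0<\Delta\le Q$ and $q=Q-\Delta$, define
$$\Theta_\rho(\Delta)=\alpha\,\mathbb E\ln\Phi(X)+\sup_{F\ge0}\Big\{\mathbb E\psi_\rho(FJ^2)-\frac{F\Delta}2\Big\},\qquad X=\frac{\sqrt q\,t-\kappa}{\sqrt\Delta},\tag{2}$$
$$S(\alpha,\kappa,c)=\sup_{\mathbb E\rho=c}\ \inf_\Delta\Theta_\rho(\Delta),\qquad \alpha_{\rm ZE}(\kappa,c)=\sup\{\alpha:S>0\}.\tag{3}$$

This is the RS entropy of [1], with the order of extremization made explicit. Indeed, maximizing over $\rho$ at fixed $c,Q,q,F$ makes $\lambda$ affine in $J^2$, and writing $\lambda=\frac12((f-F)J^2-E)$ gives their expression. Doing that maximization before the minimization over $\Delta$ can only increase $S$, so parts (a) and (c) below also hold for that order. For $|J|=1$ the only profile is $\rho=c$.

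**Theorem.** *Let $0<c<1$ and $\kappa\in\mathbb R$.*

*(a) If $\alpha>\alpha_{\rm ZE}$, then $\mathcal N=0$ whp.*

*(b) If $|J|=1$ and $\alpha<\alpha_{\rm ZE}$, then $N^{-1}\ln\mathcal N\to S(\alpha,\kappa,c)>0$ in probability. Hence the capacity equals $\alpha_{\rm ZE}(\kappa,c)$.*

*(c) Suppose that*
$$\limsup_{\delta\to0}\frac{\mathbb P(|J|\le\delta)}{\delta^2\ln^2(1/\delta)}=\infty,\tag{4}$$
*as holds for Gaussian $J$. Then there is $\alpha_1<\alpha_{\rm ZE}$ such that $\mathcal N=0$ whp for every $\alpha\ge\alpha_1$.*

We first need some regularity of (3).

**Lemma 1.** *Let $(\alpha,\kappa,c)$ range over a compact subset of $(0,\infty)\times\mathbb R\times(0,1)$. There is $v_0>0$ such that, for every profile, restricting to $\Delta/Q\ge v_0$ leaves $(\inf\Theta_\rho)_+$ unchanged. Moreover $S_+$ is locally Lipschitz.*

*Proof.* All estimates are uniform in $\rho$. Since $J$ has no atom at zero, $Q$ is bounded away from zero. From $y_+\le\ln(1+e^y)\le y_++\ln2$ we get
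$$0\le\mathbb E\psi_\rho(FJ^2)-a_\rho\sqrt F\le\ln2$$
with a bounded $a_\rho\ge0$. Also $\ln\Phi(y)=-y_-^2/2-\ln(1+y_-)+O(1)$, and $\mathbb E(\kappa-\sqrt q\,t)_+^2$ is 1-Lipschitz in $q$. Therefore
$$\Theta_\rho(\Delta)=\frac{\Gamma_\rho}{2\Delta}-\alpha\,\mathbb E\ln(1+X_-)+O(1),\qquad\Gamma_\rho=a_\rho^2-\alpha\,\mathbb E(\kappa-\sqrt Q\,t)_+^2 .$$
As $\Delta\to0$, the term $\mathbb E\ln(1+X_-)$ diverges and is $O(\ln(1/\Delta))$.

Fix $\Delta_1$ so small that the last two terms sum to at most $-1$ at $\Delta=\Delta_1$. If $\Gamma_\rho\le2\Delta_1$, then $\Theta_\rho(\Delta_1)\le0$. Otherwise $\Theta_\rho(\Delta)\to\infty$ uniformly as $\Delta\to0$. This proves the first claim.

For $\Delta/Q\ge v_0$ the variable $F$ may be confined to a bounded interval. At fixed $\Delta/Q$, expression (2) is then Lipschitz in $\alpha$, $\kappa$ and its explicit dependence on $Q$. To move $c$ to $c'$, mix $\rho$ with the constant profile $0$ or $1$, with weight $\varepsilon=O(|c-c'|)$. This changes $Q$ by $O(\varepsilon)$, and by concavity it lowers $\mathbb E\psi_\rho$ by at most $O(\varepsilon)$. ∎

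By Jensen's inequality $\mathbb E\ln\Phi(X)\le\ln\Phi(-\kappa/\sqrt Q)$, so $S$ decreases at least linearly in $\alpha$. The constant profile has $a_\rho>0$ and gives $S>0$ for small $\alpha$. Hence $0<\alpha_{\rm ZE}<\infty$, the entropy $S$ is positive below $\alpha_{\rm ZE}$ and negative above it, and $S_+(\alpha_{\rm ZE})=0$.

## 3. An upper bound for arbitrary couplings

We interpolate between the perceptron and a decoupled system. Following Mourrat [10], we work at a point where an auxiliary field is optimized. For the RS bound, two Ghirlanda–Guerra identities [11] and one sum of squares then suffice.

**Lemma 2.** *Let $u$ be smooth and bounded, with bounded derivatives. For any nonempty family of vectors $w$, indexed by masks, with $|w|^2=QN$, and for $0<\Delta\le Q$,*
$$\frac1N\mathbb E\ln\sum_we^{\sum_\mu u((Ww)_\mu)}\le\alpha g_u+\sup_{a\ge0}\Big\{\frac1N\mathbb E\ln\sum_we^{az\cdot w}-\frac{a^2\Delta}2\Big\}+o(1),$$
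*uniformly in the family. Here $g_u=\mathbb E\ln\mathbb E_\theta\, e^{u(\sqrt q\,t+\sqrt\Delta\,\theta)}$, and $z,\theta$ are standard Gaussian.*

*Proof.* Define
$$y_\mu=\sqrt s\,(Ww)_\mu+\sqrt{1-s}\,(\sqrt q\,t_\mu+\sqrt\Delta\,\theta_\mu),\qquad Z(s,a)=\sum_w\mathbb E_\theta\,e^{\sum_\mu u(y_\mu)+az\cdot w},$$
and $\varphi=N^{-1}\mathbb E\ln Z$. Brackets denote the Gibbs average over independent copies of $(w,\theta)$. Put
$$R_{12}=\frac{w^1\cdot w^2}N,\qquad T_{12}=\frac1N\sum_\mu u'(y^1_\mu)u'(y^2_\mu).$$
Gaussian integration by parts gives
$$\partial_s\varphi=-\tfrac12\mathbb E\langle(R_{12}-q)T_{12}\rangle,\qquad\partial_a\varphi=a(Q-\mathbb E\langle R_{12}\rangle).$$

Fix $\varepsilon>0$ and let $\Psi(s)=\max_a\{\varphi(s,a)-a^2\Delta/2+\varepsilon a\}$. Since $\varphi$ is even and $\sqrt Q$-Lipschitz in $a$, a maximizer is positive and bounded. At a maximizer,
$$\mathbb E\langle R_{12}\rangle=q+\varepsilon/a\ge q,\qquad\varphi(s,a+b)\le\varphi(s,a)+b\,\partial_a\varphi+\Delta b^2/2\quad(b\in\mathbb R).$$

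Let $D=z\cdot w/N-\partial_a\varphi$. For $b>0$, Jensen's inequality gives
$$b\langle|D|\rangle\le N^{-1}\ln\langle e^{bND}+e^{-bND}\rangle.$$
The Gaussian Poincaré inequality gives $\operatorname{Var}\ln Z=O(N)$. Hence $\mathbb E\langle|D|\rangle\le\Delta b/2+O(1/(b\sqrt N))$, which tends to zero for $b=N^{-1/4}$.

Write $\mathcal A=\mathbb E\langle T_{12}R_{12}\rangle$ and $\mathcal B=\mathbb E\langle T_{12}\rangle\,\mathbb E\langle R_{12}\rangle$. Note that $a\ge\varepsilon/\Delta$, because $R_{12}\le Q$. Integrating by parts in $z$ in $\mathbb E\langle D^1T_{12}\rangle=o(1)$ and $\mathbb E\langle D^3T_{12}\rangle=o(1)$ gives
$$2\,\mathbb E\langle T_{12}R_{13}\rangle=\mathcal A+\mathcal B+o(1),\qquad3\,\mathbb E\langle T_{12}R_{34}\rangle=\mathcal A+2\mathcal B+o(1).$$
On the other hand,
$$\langle T_{12}(R_{12}-2R_{13}+R_{34})\rangle=\frac1{N^2}\sum_{\mu,i}\big(\langle u'(y_\mu)w_i\rangle-\langle u'(y_\mu)\rangle\langle w_i\rangle\big)^2\ge0.$$
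Taking expectations yields $\mathcal A\ge\mathcal B-o(1)$. Since $\langle T_{12}\rangle\ge0$ and $\mathbb E\langle R_{12}\rangle\ge q$, we get $\partial_s\varphi\le o(1)$ at every maximizer.

The function $\Psi$ is Lipschitz, and almost everywhere its derivative equals $\partial_s\varphi$ at a maximizer. Thus $\varphi(1,0)\le\Psi(1)\le\Psi(0)+o(1)$. Let $\varepsilon\to0$. ∎

**Proposition 3.** *Let $\mathcal C\subset(0,1)$ be a closed interval, and consider the masks whose concentration is within $1/N$ of $\mathcal C$.*

*(i) If $S(\alpha,\kappa,c)<b$ for all $c\in\mathcal C$, then whp fewer than $e^{Nb}$ of them are solutions.*

*(ii) For $0<\eta<1/2$, whp the number of them that violate at most $\eta N$ of the conditions (1) is at most*
$$\exp N\Big(\max_{\mathcal C}S_++C\eta\ln\frac1\eta\Big),$$
*where $C$ is locally uniform in the parameters.*

*Proof.* Condition on the couplings, whose empirical law converges almost surely together with its second moment. Fix a profile $\rho$, a value of $\Delta$, and $\varepsilon>0$. A *neighbourhood* of $\rho$ consists of the masks for which $N^{-1}\sum_ix_if(|J_i|)$ is within $\varepsilon$ of $\mathbb E[\rho f]$, for finitely many continuous $f=O(1+J^2)$.

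Include $f=J^2$, and rescale the vectors $(J_ix_i)$ to length $\sqrt{QN}$. This alters stabilities by $O(\varepsilon)$. In Lemma 2 only bounded $a$ matter, and the expression is uniformly Lipschitz in $a$, so a finite grid suffices.

For each grid point, choose a bounded continuous $\lambda(|J|)$ that attains $\mathbb E\psi_\rho(a^2J^2)$ up to $\varepsilon$, and include $f=\lambda$. Inserting the factor $\exp\sum_i\lambda(|J_i|)x_i$ and extending the sum to all masks gives
$$N^{-1}\mathbb E\ln\sum_we^{az\cdot w}\le\mathbb E\psi_\rho(a^2J^2)+O(\varepsilon)+o(1).$$
By Lemma 2 and the variance bound, the normalized logarithm of the partition function of this neighbourhood is whp at most (2), with $\mathbb E\ln\Phi(X)$ replaced by $g_u$, plus $O(\varepsilon)$.

Suppose a neighbourhood has been chosen for each profile. Profiles form a weak-* compact set, and every sequence of masks has a subsequence converging to a profile. So finitely many of these neighbourhoods cover all our masks for large $N$.

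For (i), choose $\Delta$ with $\Theta_\rho(\Delta)<b$. Take $u\le0$ vanishing on a neighbourhood of $[\kappa,\infty)$. As $u$ decreases to $-\infty$ on $(-\infty,\kappa)$, $g_u$ decreases to $\mathbb E\ln\Phi(X)$. Choose $u$ first and then $\varepsilon$.

For (ii), Lemma 1 provides $\Delta\ge v_0Q$ with $\Theta_\rho(\Delta)\le S_+$. Let $u$ decrease to $-\beta\mathbf 1_{(-\infty,\kappa)}$, so that each mask being counted has weight at least $e^{-\beta\eta N}$. With $\gamma=v_0/2$, the limit of $g_u$ is at most
$$\mathbb E\ln(\Phi(X)+e^{-\beta})\le\mathbb E\ln\Phi(X)+\gamma^{-1}e^{-\gamma\beta}\,\mathbb E\Phi(X)^{-\gamma}.$$
The last expectation is bounded because $\operatorname{Var}X\le1/v_0$. Take $\beta=\gamma^{-1}\ln(1/\eta)$. ∎

Part (i) proves Theorem (a) and the upper bound in (b).

## 4. Learning with weak bonds

We now prove (c). By switching weak bonds, a single solution generates exponentially many near-solutions. Proposition 3 leaves no room for them when $S$ is close to zero.

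Let $\tau=\frac12\mathbb P(|J|\le\delta)$, and fix a set $I$ of $\lfloor\tau N\rfloor$ bonds with $|J_i|\le\delta$. Put
$$\varepsilon=2\delta\sqrt\tau\,\ln(1/\tau),\qquad\eta=\tau/\ln^2(1/\tau).$$
Along a sequence $\delta\to0$ that realizes (4), we have $\tau\to0$ and
$$\varepsilon=o(\tau),\qquad\eta\ln(1/\eta)=o(\tau).\tag{5}$$

For fixed $y\in\{-1,0,1\}^I$, the sums $\sum_{i\in I}W_{\mu i}J_iy_i$ are independent centred Gaussians of variance at most $\tau\delta^2$. Each lies below $-\varepsilon$ with probability at most $\exp(-2\ln^2(1/\tau))$. The probability that $\eta N$ of them do so is at most
$$\Big(\frac{ep}{\eta N}\Big)^{\eta N}e^{-2\tau N}=e^{-N(2\tau-o(\tau))}.$$
Since $\ln3<2$, for small $\delta$ this whp happens for no $y$.

Suppose a solution exists. Switch any $\lfloor\vartheta\tau N\rfloor$ of its entries in $I$. This produces $\exp N(\tau h(\vartheta)+o(1))$ masks, with concentrations within $\vartheta\tau+1/N$ of $c$. Each violates at most $\eta N$ conditions at stability $\kappa-\varepsilon$.

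Take $\alpha_1=\alpha_{\rm ZE}-\vartheta\tau$. By Proposition 3(ii), Lemma 1 and $S_+(\alpha_{\rm ZE})=0$, at load $\alpha_1$ there are whp at most
$$\exp\big[CN\big(2\vartheta\tau+\varepsilon+\eta\ln(1/\eta)\big)\big]$$
such masks, with $C$ independent of $\vartheta$ and of small $\delta$.

Choose $\vartheta$ so small that $h(\vartheta)>3C\vartheta$, and then choose $\delta$ small using (5). The two counts are incompatible, so whp there is no solution at load $\alpha_1$. Further patterns cannot create one. This proves (c).

## 5. Learning with binary couplings

Let $|J|=1$, and absorb the signs into $W$. This section proves the following statement.

**Proposition 4.** *Let $S=S(\alpha,\kappa,c)>0$ and $\varepsilon>0$, and prescribe any number $cN+o(N)$ of kept bonds. Then whp at least $e^{N(S-\varepsilon)}$ such masks satisfy $|(\kappa\mathbf 1-Wx)_+|\le\varepsilon\sqrt N$.*

As in [12, 4, 7], we condition on a message passing iteration. We then compute the entropy of a planted model, in place of a second moment. A different planted model is used for the upper bound in [5].

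### 5.1 The saddle point

Define
$$M=\Phi'/\Phi,\qquad A=-M',\qquad K=-\ln\Phi-M^2/2,$$
$$m(z)=\frac1{1+e^{-z-\lambda}},\qquad n(y)=\frac1{\sqrt\Delta}M\Big(\frac{y-\kappa}{\sqrt\Delta}\Big).$$
Inside expectations, $m$ and $n$ are evaluated at $\sqrt Ft$ and $\sqrt q\,t$, and $\lambda$ is fixed by $\mathbb Em=c$. Differentiation gives
$$2\psi_c'(F)=\mathbb Em',\qquad4\psi_c''(F)=\mathbb Em'''-(\mathbb Em'')^2/\mathbb Em'\le0.$$
The inequality holds because $\mathbb Em'$, as a function of $\lambda$, is a convolution of log-concave functions. (A more general convexity at fixed magnetization appears in [13].) Being analytic, positive and $O(F^{-1/2})$, the function $2\psi_c'$ decreases strictly from $c(1-c)$ to $0$.

The maximizer $F$ in (2) is therefore unique, and $\Theta'(\Delta)=\frac12(\alpha\mathbb En^2-F)$. This is positive for $\Delta\ge c(1-c)$, where $F=0$. By Lemma 1 the minimum is attained, and there
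$$F=\alpha\,\mathbb En^2,\qquad\Delta=\mathbb E\,m(1-m),\qquad q=\mathbb Em^2 .$$
We fix these values. Integration by parts gives $\mathbb Eh(m)=\psi_c(F)-F\Delta$, and so
$$S=H_0-\alpha k,\qquad H_0=\mathbb Eh(m),\qquad k=\mathbb EK(X).\tag{6}$$

### 5.2 Two inequalities

The first inequality concerns a single pattern. Condition a standard Gaussian to exceed $-\xi$, and subtract its mean $M=M(\xi)$. The result has variance $1-A(\xi)\in(0,1)$. Its density with respect to the standard Gaussian is
$$\ell_\xi(y)=\Phi(\xi)^{-1}e^{-My-M^2/2}\,\mathbf 1\{y+\xi+M\ge0\}.$$
One checks that $\mathbb E[\ell_\xi\ln\ell_\xi]=K(\xi)$ and $\ln\sup\ell_\xi=K(\xi)+A(\xi)$.

For a Brownian motion $B$, let $L_r=\mathbb E[\ell_\xi(B_1)\mid B_r]$ and
$$D_\xi(v)=K(\xi)-\mathbb E[L_{1-v}\ln L_{1-v}].$$
Put $\omega(v)=3v^{2/3}-2v$, which is increasing on $[0,1]$.

**Lemma 5.** *For all $\xi\in\mathbb R$ and $v\in[0,1]$, we have $K(\xi)\ge\frac34A(\xi)^2$ and $D_\xi(v)\ge K(\xi)\,\omega(v)$.*

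*Proof.* Put $\delta=\xi+M>0$, $V=1-A$ and $T=\delta^2-V$. Then
$$A=M\delta,\qquad\delta'=V,\qquad A'=-MT,\qquad K'=-MV.$$
Hence $(K-\frac34A^2)'=-MV(1-\frac32U)$, where $U=AT/V$. Since $K$ and $A$ vanish at $+\infty$, it suffices to show $U\le2/3$.

The function $U$ tends to zero at $+\infty$. It also does so at $-\infty$, where the rescaled overshoot of the Gaussian becomes exponential and $\delta^2/V\to1$. At a positive maximum put $\sigma=T/V$. There
$$0=\delta\,(\ln U)'=3V+2V/\sigma-\sigma-1,$$
so $V=\sigma(\sigma+1)/(3\sigma+2)$, and
$$U=\frac{\sigma(2+2\sigma-\sigma^2)}{3\sigma+2}\le\frac23 .$$
The last inequality is equivalent to $6\sigma^2-3\sigma^3\le4$, and the left side is at most $32/9$.

For the second claim, tilt the Wiener measure by $\ell_\xi(B_1)$, with expectation $\tilde{\mathbb E}$. Put $v=1-r$ and $\xi_r=(\xi+B_r+Mr)/\sqrt v$. Then
$$L_r=e^{-MB_r-M^2r/2}\,\Phi(\xi_r)/\Phi(\xi).$$
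Under the tilt, $B$ has drift $b_r=M(\xi_r)/\sqrt v-M$. By Itô's formula $b$ is a martingale started at $0$, with diffusion coefficient $-A(\xi_r)/v$. Girsanov's formula gives $\mathbb E[L_r\ln L_r]=\frac12\int_0^r\tilde{\mathbb E}b^2$. Consequently
$$D'=\tfrac12\tilde{\mathbb E}b_r^2,\qquad D''=-\frac{\tilde{\mathbb E}A(\xi_r)^2}{2v^2},\qquad D=\tilde{\mathbb E}\ln\frac{L_1}{L_r}=-\tilde{\mathbb E}\ln\Phi(\xi_r)-\frac{vM^2}2 .$$
Since $\tilde{\mathbb E}M(\xi_r)^2=v(M^2+\tilde{\mathbb E}b_r^2)$, the function $G=D-vD'$ equals $\tilde{\mathbb E}K(\xi_r)$. The first claim now gives $G\ge\frac32vG'$.

As $G(1)=D(1)=K(\xi)$, it follows that $G(v)\ge K(\xi)v^{2/3}$. Integrating $(D/v)'=-G/v^2$ from $v$ to $1$ finishes the proof. ∎

The second inequality concerns a single bond. Given $m=m(\sqrt Ft)$, let a bit $x$ have mean $m$. Let $H(s)$ be its conditional entropy given $m$ and $\sqrt s\,x+z$, where $z$ is standard Gaussian. Thus $H(0)=H_0$.

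**Lemma 6.** *We have $H_0\,\mathbb E[m^2(1-m)^2]\le\frac34\Delta^2$ and $H(s)\le H_0\big(1+s\Delta/(4H_0)\big)^{-2}$.*

*Proof.* Let $p_0$ be the density of $(\sqrt Ft+\lambda)/2$. Let $\gamma$ be $e^{-s/8}$ times the convolution of $p_0\operatorname{sech}$ with the centred Gaussian of variance $s/4$. The function $\gamma$ is log-concave. By Bayes' rule, half the posterior log-odds has density $\gamma\cosh$. So
$$H=\int\gamma f,\qquad f(y)=\cosh y\,\ln(2\cosh y)-y\sinh y.$$
We have $\partial_s\gamma=-\frac18(1-\partial^2)\gamma$, together with
$$(1-\partial^2)f=\operatorname{sech},\qquad(1-\partial^2)\operatorname{sech}=2\operatorname{sech}^3.\tag{7}$$
Hence $H'=-\frac18\int\gamma\operatorname{sech}$ and $H''=\frac1{32}\int\gamma\operatorname{sech}^3$. We claim that $HH''\le\frac32H'^2$, that is,
$$\int\gamma f\,\int\gamma\operatorname{sech}^3\le\frac34\Big(\int\gamma\operatorname{sech}\Big)^2.\tag{8}$$

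Scale $\gamma$ so that the log-concave function $\chi=\gamma*\operatorname{sech}^3$ has $\chi(0)=1$. Put
$$a_\pm=\int_0^\infty e^{-y}\chi(\pm y)\,dy,\qquad b_\pm=\int_0^\infty ye^{-y}\chi(\pm y)\,dy,\qquad\sigma=a_++a_- .$$
The inverse of $1-\partial^2$ is convolution with $\frac12e^{-|y|}$. So (7) gives
$$\int\gamma\operatorname{sech}=\sigma,\qquad\int\gamma f=\tfrac12(\sigma+b_++b_-).$$

The log-concave function $e^{-y}\chi(\pm y)$ has the same value at $0$ and the same integral as $e^{-y/a_\pm}$. Their difference is first nonnegative and then nonpositive. Hence $b_\pm\le a_\pm^2$.

Next, the substitution $y\mapsto\tanh y$ shows that
$$\int_0^\infty e^{-y}\operatorname{sech}^3(w\mp y)\,dy=\tfrac14(1+e^{\pm2w})\operatorname{sech}^3w.$$
Thus $4a_\pm-1$ is the mean of $e^{\pm2w}$ under the probability density $\gamma\operatorname{sech}^3$. By Cauchy–Schwarz, $(4a_+-1)(4a_--1)\ge1$. This gives $a_+a_-\ge\sigma/4$ and $\sigma\ge1$. Therefore
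$$\int\gamma f\le\tfrac12(\sigma+\sigma^2-2a_+a_-)\le\tfrac12\sigma^2+\tfrac14\sigma\le\tfrac34\sigma^2,$$
which is (8).

At $s=0$ we have $H'=-\Delta/2$ and $H''=\frac12\mathbb E[m^2(1-m)^2]$, which gives the first assertion. Inequality (8) also says that $H^{-1/2}$ is convex. Comparison with its tangent at $0$ gives the second. ∎

The two lemmas contain the same constant $3/4$. This is why $S>0$ is the only condition needed below.

### 5.3 A planted model

Divide the bonds into blocks of sizes between $\sqrt N$ and $2\sqrt N$. Let $\bar m\in[0,1]^N$ be constant on blocks, with integer block sums, and suppose its empirical law converges to the law of $m$.

Let $\Omega$ be the set of masks with the same block sums as $\bar m$. Then $\ln|\Omega|=NH_0+o(N)$. For $x\in\Omega$ put $y=x-\bar m$ and $\hat y=y/|y|$. The quantity $|y|^2=N\Delta_N$ does not depend on $x$, and $\Delta_N\to\Delta$.

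In the *planted model*, $x$ is uniform on $\Omega$. Given $x$, the rows $(X_\mu,g_\mu)$ are independent. Each $X_\mu$ is a copy of $X$, and $g_\mu\in\mathbb R^N$ has density $\ell_{X_\mu}(g\cdot\hat y)$ with respect to the standard Gaussian. In the *null model*, $g_\mu$ is standard Gaussian.

**Lemma 7.** *The relative entropy of the planted law of $p$ rows with respect to their null law is $o(N)$.*

*Proof.* We use a comparison argument of Hamilton–Jacobi type, an approach to inference problems due to Mourrat [14].

Let the data consist of $j$ rows and the observation $\sqrt s\,y+z$, which is replaced by $z$ in the null model. Let $Nf_N(j,s)$ be the conditional entropy of $x$ given the data. Let $\mathcal L_s$ be the log-likelihood ratio of the data, so that in the planted model
$$\mathbb E\mathcal L_s=jk+sN\Delta_N/2-\ln|\Omega|+Nf_N(j,s).\tag{9}$$
By (6), it suffices to show $\limsup f_N(p,0)\le H_0-\alpha k$.

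Brackets now denote the posterior average, and $\Sigma$ is the posterior covariance matrix of $y$. The standard identities for Gaussian channels [15] read
$$N\partial_sf_N=-\tfrac12\mathbb E\operatorname{tr}\Sigma,\qquad\partial_s\mathbb E\operatorname{tr}\Sigma=-\mathbb E\operatorname{tr}\Sigma^2.\tag{10}$$
One row lowers $Nf_N$ by at most $k$. So along subsequences $f_N(\lfloor\beta N\rfloor,s)$ converges locally uniformly to a Lipschitz function $f(\beta,s)$, convex in $s$. Subadditivity of entropy gives $f(\beta,s)\le f(0,s)\le H(s)$.

*Step 1: $\operatorname{Var}\mathcal L_s=O(N)$.* Permutations within blocks act transitively on $\Omega$, so the conditional law of $\mathcal L_s$ given $x$ does not depend on $x$. Adding a row changes $\mathcal L_s$ by $\ln L$, where $L=\langle\ell_X(g\cdot\hat y)\rangle$ is the conditional density of that row. Its second moment is
$$\mathbb E_{\rm null}[L\ln^2L]\le1+\mathbb E(K(X)+1)^2<\infty,$$
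where the subscript refers to the new row. Apply the Efron–Stein inequality to the rows and the Poincaré inequality to $z$.

*Step 2: the information in one row.* Fix $\beta>0$, $s\ge0$ and $j=\lfloor\beta N\rfloor$. By (10) there is $s'\in[s,s+N^{-1/2}]$ with $\mathbb E\operatorname{tr}\Sigma^2\le N^{3/2}$. At $s'$, with $r=|\langle\hat y\rangle|^2$, it follows that
$$\mathbb E\langle(\hat y^1\cdot\hat y^2-r)^2\rangle\to0.$$

The conditional mutual information between $x$ and one more row is $k-\mathbb E_{\rm null}[L\ln L]$. For fixed $X$, each Gaussian moment of $L$ is the posterior average of a continuous function of finitely many overlaps. It therefore differs from the same moment of $L_r$ by a quantity tending to zero in probability.

Both $L$ and $L_r$ lie in $[0,\sup\ell_X]$, so we may approximate $L\ln L$ by polynomials. Dominated convergence in $X$ and Lemma 5 show that the information equals
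$$\mathbb ED_X(1-r)+o(1)\ge k\,\mathbb E\,\omega(1-r)+o(1).$$

*Step 3: a bound on $r$.* Raising $s'$ to $s'+\eta$ amounts to adding an independent observation $\sqrt\eta\,y+z'$. The relative entropy of a law with respect to the standard Gaussian is at least half its squared mean. Hence
$$\tfrac12\eta N\Delta_N\,r\le\mathbb E[\mathcal L_{s'+\eta}-\mathcal L_{s'}\mid\text{data at }s'].$$
By Step 1, the right side has variance $O(N)$. By (9), up to an error vanishing in probability,
$$1-r\ge\frac{2\big(f(\beta,s)-f(\beta,s+\eta)\big)}{\eta\Delta}.$$

The observations are independent given $x$, so a row carries more information when fewer data are known. The bound from Step 2 thus applies to each of the first $j$ rows at level $s$. Letting $N\to\infty$ and then $\eta\to0$, we obtain for $\beta'<\beta$
$$f(\beta',s)-f(\beta,s)\ge(\beta-\beta')\,k\,\omega\big(-2\partial_s^+f(\beta,s)/\Delta\big).\tag{11}$$
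By (10), the argument of $\omega$ lies in $[0,1]$.

*Step 4: comparison.* For $0\le\beta\le\alpha$ the number $E=H_0-\beta k$ is positive, because $S>0$. Put
$$\theta=\big(1+s\Delta/(4E)\big)^{-1},\qquad\bar f=E\theta^2.$$
Then $\partial_s\bar f=-\Delta\theta^3/2$ and $\partial_\beta\bar f=-k\,\omega(\theta^3)$. Lemma 6 gives $f(0,s)\le\bar f(0,s)$.

Suppose $f-\bar f-\varepsilon\beta$ is positive somewhere, for some $\varepsilon>0$. Since $f\le H(s)\to0$ as $s\to\infty$, it attains its maximum, at a point with $\beta>0$. There $-2\partial_s^+f/\Delta\ge\theta^3$. By (11), slightly lowering $\beta$ then increases $f-\bar f-\varepsilon\beta$, a contradiction.

Hence $f(\alpha,0)\le\bar f(\alpha,0)=H_0-\alpha k$. ∎

### 5.4 Proof of Proposition 4

Starting from $m^0=\sqrt q\,\mathbf 1$ and $n^{-1}=0$, iterate
$$Y^l=Wm^l-\Delta n^{l-1},\quad n^l=n(Y^l),\quad Z^{l+1}=W^{\mathsf T}n^l-\alpha(\mathbb En')\,m^l,\quad m^{l+1}=m(Z^{l+1}).$$
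The functions $m$ and $n$ are Lipschitz, so state evolution [16] applies. For finitely many steps, the joint empirical laws of the $Y^l$, and of the $Z^{l+1}$, converge in probability with second moments. The limits are centred Gaussian, with covariances $\lim m^l\cdot m^{l'}/N$ and $\lim n^l\cdot n^{l'}/N$ respectively. By section 5.1 the variances are $q$ and $F$.

For centred jointly Gaussian $Y,Y'$ of equal variance, the Hermite expansion gives $\mathbb E(\phi(Y)-\phi(Y'))^2\le\mathbb E\phi'(Y)^2\,\mathbb E(Y-Y')^2$. So the limiting mean squared differences of successive iterates contract by the factor
$$\alpha\,\mathbb En'^2\,\mathbb Em'^2=\frac{\alpha\,\mathbb EA(X)^2}{\Delta^2}\,\mathbb E[m^2(1-m)^2]\le\frac{\alpha k}{H_0}<1,\tag{12}$$
by Lemmas 5 and 6. This is the de Almeida–Thouless condition, which was checked numerically in [1]. Fix $d$ such that $\Delta|n^d-n^{d-1}|\le\varepsilon\sqrt N/4$ whp.

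Condition on the iteration up to $Y^d$. Let $P$ project onto the span of $n^0,\dots,n^{d-1}$, and $P'$ onto the span of $m^0,\dots,m^d$. By Gaussian conditioning we may write
$$W=W_0+(1-P)\tilde W(1-P').$$
Here $W_0$ is known, has rank at most $2d+1$, and whp has bounded norm. The matrix $\tilde W$ is an independent copy of $W$.

Sort the entries of $m^d$, average them over blocks, and adjust the block sums by $o(N)$ in total. This gives $\bar m$ as in section 5.3, with the prescribed total and with $|\bar m-m^d|=o(\sqrt N)$. Also draw $p$ independent copies of $X$ and arrange them in the same order as the entries of $Y^d$. Then
$$|Y^d-\kappa\mathbf 1-\sqrt\Delta\,X|=o(\sqrt N)$$
in probability.

Now give the rows $g_\mu$ of $\sqrt N\tilde W$ the planted law. Reordering the rows does not affect Lemma 7. Given $x$ and $X$, the numbers $\nu_\mu=g_\mu\cdot\hat y$ are independent and centred, with variance at most one, and $X_\mu+M(X_\mu)+\nu_\mu\ge0$. The norm of $\tilde W$ remains bounded whp, since planting changes it only on the direction $\hat y$. We have
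$$Wy-\sqrt{\Delta_N}\,\nu=W_0y-\sqrt{\Delta_N}\,P\nu-(1-P)\tilde WP'y.$$
The vectors $y$ and $\nu$ are centred with covariance at most the identity, and $W_0,P,P'$ have bounded rank. So the right side is bounded in probability.

Moreover $Wm^d=Y^d+\Delta n^{d-1}$ still holds, and $\Delta n^d=\sqrt\Delta\,M(X)+o(\sqrt N)$. Therefore, whp,
$$\big|Wx-\kappa\mathbf 1-\sqrt\Delta\,(X+M(X)+\nu)\big|\le\varepsilon\sqrt N/2 .$$
Call a mask of the prescribed size *good* if $|(\kappa\mathbf 1-Wx)_+|\le\varepsilon\sqrt N/2$. The planted mask is thus good whp.

Its posterior probability is $|\Omega|^{-1}e^{-\mathcal L_0}\prod_\mu\ell_{X_\mu}(\nu_\mu)$. In the planted model $\mathbb P(\mathcal L_0\le-\sqrt N)\le e^{-\sqrt N}$. By the law of large numbers and (6), the posterior probability is whp at most $e^{-N(S-\varepsilon/2)}$.

Fewer than $e^{N(S-\varepsilon)}$ masks of such small probability carry posterior mass at most $e^{-N\varepsilon/2}$. So the event $\mathcal E$ that $W$ has at least $e^{N(S-\varepsilon)}$ good masks holds whp in the planted model.

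We transfer this to the original model by concentration, in the manner of [17]. The relative entropy is at least $\mathbb P_{\rm planted}(\mathcal E)\ln(1/\mathbb P_{\rm null}(\mathcal E))-\ln2$. Lemma 7 therefore gives $\mathbb P_{\rm null}(\mathcal E)\ge e^{-o(N)}$, conditionally and hence also unconditionally.

By Gaussian isoperimetry, $W$ is whp within Frobenius distance $\varepsilon/2$ of a matrix in $\mathcal E$. Such a change moves every $Wx$ by at most $\varepsilon\sqrt N/2$. ∎

## 6. A Hebb-like correction of the remaining errors

We reserve a few bonds and use them in stages to remove all violations. This follows the multistage majority idea of Kim and Roche [18]. A different repair of small squared violations is given in [19].

Fix $\alpha<\alpha_{\rm ZE}$ and small $\varepsilon,\eta>0$. For $1\le j\le j_*=\lfloor\frac12\log_2N\rfloor$, reserve $n_j=\lceil\eta2^{-j}N\rceil$ pairs of bonds. Exactly one bond of each pair will be kept. Put $\eta_j=n_j/N$ and $\kappa_j=\kappa+\varepsilon/j$.

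Apply Proposition 4 to the unreserved bonds, of which $\lfloor cN\rfloor-\sum_jn_j$ are kept. The parameters are
$$\Big(\frac{\alpha}{1-2\eta},\ \frac{\kappa+\varepsilon}{\sqrt{1-2\eta}},\ \frac{c-\eta}{1-2\eta}\Big).$$
By Lemma 1, whp there are $\exp N(S-O(\varepsilon+\eta))$ partial masks whose field vector $b$ satisfies
$$|r|\le\frac{n_j}{4\sqrt N},\qquad r=(\kappa_j\mathbf 1-b)_+,\tag{13}$$
with $j=1$. Fix one of them.

Suppose (13) holds at stage $j$. Let $\hat r=r/|r|$, or any nonnegative unit vector if $r=0$. From each of the $n_j$ pairs, keep the bond whose column of $W$ has the larger scalar product with $\hat r$. These columns are independent of the past, so the increment of $b$ can be written as
$$\frac{\hat r}{\sqrt N}\Big(\sum_{i\le n_j}\max(z_i,z_i')-\sqrt{n_j}\,\hat r\cdot\zeta\Big)+\sqrt{\eta_j}\,\zeta,$$
where $z_i,z_i'$ and $\zeta\in\mathbb R^p$ are independent and standard Gaussian.

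The bracket has mean $n_j/\sqrt\pi$ and variance $O(n_j)$. It exceeds $n_j/4$ except with probability $O(1/n_j)$. In that case the new field is at least $\kappa_j\mathbf 1+\sqrt{\eta_j}\,\zeta$ in every coordinate.

Use $\mathbb E(t-a)_+^2\le e^{-a^2/2}$ for $a\ge0$, and Markov's inequality. Condition (13) then fails at stage $j+1$ with probability at most
$$\frac C{n_j}+\frac C{\eta_j}\exp\Big(-\frac{\varepsilon^2}{2j^2(j+1)^2\eta_j}\Big).$$
For fixed $\varepsilon$, the sum over $j$ tends to zero as $N\to\infty$ and then $\eta\to0$. At the last stage $\eta_{j_*}=O(N^{-1/2})$, while $\kappa_{j_*}-\kappa=\varepsilon/j_*$. A union bound shows that whp all fields finish above $\kappa$.

Each partial mask is thus completed to a solution with probability close to one. By Markov's inequality, so are at least half of them simultaneously. Distinct partial masks give distinct solutions, each with exactly $\lfloor cN\rfloor$ bonds. Letting $N\to\infty$, then $\eta\to0$, and then $\varepsilon\to0$ proves the lower bound in (b). The theorem is proved.

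**Corollary.** *At $\kappa=0$, the perceptron with a nonzero coupling vector in $\{0,1\}^N$ has capacity $\sup_c\alpha_{\rm ZE}(0,c)$, computed with $|J|=1$.*

*Proof.* The lower bound is (b). For $\alpha$ above the supremum, choose $0<c_0<1/2$ with $h(c_0)<\alpha\ln2$. A nonzero mask is a solution with probability $2^{-p}$, so a union bound excludes concentrations outside $[c_0,1-c_0]$. Proposition 3(i) excludes the others. ∎

This supremum is the number evaluated as approximately $0.59$ in [1, 2].

## 7. Conclusion

For couplings $\pm1$, the capacity of learning by dilution is the zero of the RS entropy, at every concentration and stability. Below that load the RS entropy is exact. For Gaussian couplings, solutions disappear while the RS entropy is still positive, so the ZE rule overestimates the capacity at every concentration.

The difference comes from the weak bonds. The ZE rule rests on the picture that solutions are frozen, as is known for the Ising perceptron [20]. Under condition (4), switching weak bonds gains more entropy than it costs in stability.

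We have not determined the exact capacity for Gaussian couplings. Non-Gaussian patterns and outputs given by a teacher are also left for future work.
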